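\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tv}{\mathrm{TV}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\title{Total Variation Estimates and an Algebraic Rate\\
for Hydrodynamic Limits with Shocks\\ in Several Space Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
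\maketitle

\begin{abstract}
\noindent On the Euler time scale, the asymmetric simple exclusion process on a lattice of mesh $1/n$ converges to the entropy solution of a scalar conservation law. We prove that, in every dimension $d\ge2$ and for all data of bounded variation, the error is at most a negative power of $n$, before and after the formation of shocks. The same holds for misanthrope processes with bounded occupation numbers. The proof first bounds the total variation of the mean density and deduces that the law of the process stays close to a product measure. Rates for local equilibrium and for the specific entropy follow.

\smallskip
\noindent\textit{2020 Mathematics Subject Classification:} 60K35, 35L65, 82C22.
\end{abstract}

\section{Introduction}

The scalar conservation law in $d$ space dimensions
\begin{equation}\label{eq:cl}
\left\{\begin{array}{ll}
\partial_t u+\dv\big(m\,f(u)\big)=0 &\quad (t,x)\in\,]0,+\infty[\,\times\T^d\\
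u(0,x)=u_o(x) &\quad x\in\T^d
\end{array}\right.
\end{equation}
with $m\in\R^d$ and $f(u)=u(1-u)$ describes the asymmetric simple exclusion process on large scales. Rezakhanlou~\cite{Rez} proved that the empirical density converges to the entropy solution for all times, and his theorem also covers the misanthrope processes of~\cite{Coc}; see also~\cite[Chapter~8]{KL}. It does not say how fast the convergence is. Here we show that, for $d\ge2$ and $u_o$ of bounded variation, the error is $O(n^{-\gamma})$ on bounded time intervals, where $1/n$ is the mesh and $\gamma>0$ is explicit. Nothing is assumed on the structure of the solution, and the error is measured on the whole law of the configuration.

In one dimension the process can be described by a height function, and this is at the basis of the results in~\cite{BGRS,Sep}. For totally asymmetric nearest neighbour jumps even the fluctuations are known~\cite{Joh}. There is no such description when $d\ge2$. The relative entropy method~\cite{Yau} works in any dimension and can be made quantitative~\cite{JM}, but it needs a smooth solution. Rates in a Wasserstein distance like the one used below were obtained by Marahrens, Menegaki and Mouhot~\cite{MMM}, for symmetric zero range processes on the diffusive time scale. We know of no rate in several dimensions that remains valid once shocks appear.

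The obstacle lies in a central step of~\cite{Rez}. There the process is coupled with a stationary one, and the two are shown to become locally ordered. The coupled process has no explicit invariant measure, so that entropy estimates do not apply to it, and the ordering comes from a qualitative argument.

We avoid this step by following the plan that Colombo, Mercier and Rosini~\cite{CMR} used for balance laws. They first compare a solution with its own translates to bound its total variation. They then insert this bound in the doubling of variables to estimate the distance from the solution of another equation. For our particle systems, the comparison with translates shows at once that the \emph{mean} density has bounded variation. The main work is to transfer this information to the random configuration. Averages over many more than $n$ sites are close to their mean, while sites at lattice distance much smaller than $\sqrt n$ are almost exchangeable. If $d\ge3$, a single cube meets both requirements. The case $d=2$ is critical, and there we use thin regions along $m$ together with the nonlinearity of $f$. It follows that the process can be restarted from a product measure at a small cost. Its mean then evolves as a monotone scheme, to which the doubling of variables applies.

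Several tools are classical: the basic coupling~\cite{Lig}, the entropy production and one block estimates~\cite{GPV}, Marton's site by site coupling~\cite{Mar}, and the analysis of monotone schemes by Kuznetsov~\cite{Kuz} and by Crandall and Majda~\cite{CM}. For $d=2$ we use a quantitative form of Tartar's compensated compactness~\cite{Tar}, close to~\cite{GP}. Compensated compactness was applied to particle systems in~\cite{FT}.

Our exponents are small and we do not expect them to be optimal. The case $d=1$ and unbounded occupation numbers are not treated. As an application, we give quantitative versions, on the torus, of the conservation of local equilibrium~\cite{Lan} and of the convergence of the specific entropy~\cite{Kos}.

Section~\ref{sec:main} contains the notation and the main results, and Section~\ref{sec:appl} the application. Theorems~\ref{thm:tv} and~\ref{thm:rate} are proved in Sections~\ref{sec:tv} and~\ref{sec:rate}.

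\section{Notation and Main Results}\label{sec:main}

Fix integers $d\ge2$ and $K\ge1$. Let $E=\{0,\dots,K\}$, $\T^d=\R^d/\Z^d$ and $\T_n=(n^{-1}\Z^d)/\Z^d$. A function on $\T_n$ is identified with the function on $\T^d$ that is constant on each cell $Q_x=x+[0,1/n[^d$. The norms $\|\cdot\|_r$, and integrals with no measure specified, refer to the Lebesgue measure on $\T^d$. For a function $u$ on $\T^d$, we denote by $\bar u$ its cell averages and set $\tv(u)=\sum_i|D_iu|(\T^d)$. Recall that
\begin{equation}\label{eq:bv}
\|u(\cdot+z)-u\|_1\le|z|\,\tv(u),\qquad
\tv(\bar u)\le\tv(u),\qquad
\|\bar u-u\|_1\le\frac{\sqrt d}{n}\,\tv(u).
\end{equation}
A \emph{configuration} is a map $\eta\colon\T_n\to E$, and a \emph{profile} is a map $a\colon\T_n\to[0,K]$. For a profile,
\[
\tv(a)=\int|\nabla_na|,\qquad\text{where}\qquad
|\nabla_na|(x)=n\sum_{i=1}^d|a(x+e_i/n)-a(x)| .
\]

Let $\eta^{x\to y}$ be obtained from $\eta$ by moving one particle from $x$ to $y$. We consider the Markov process $\eta_t$ with generator
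\begin{equation}\label{eq:gen}
\cL F(\eta)=n\sum_{x\in\T_n}\sum_{z\in\Z^d}p(z)\,b\big(\eta(x),\eta(x+z/n)\big)\big[F(\eta^{x\to x+z/n})-F(\eta)\big]
\end{equation}
and semigroup $P_t=e^{t\cL}$. We assume the following.
\begin{description}
\item[(H1)] $p\colon\Z^d\to[0,+\infty[$ has finite support, $p(0)=0$, $\supp p$ generates the group $\Z^d$, and $m=\sum_z z\,p(z)\ne0$.
\item[(H2)] $b\colon E^2\to[0,+\infty[$ is nondecreasing in the first variable and nonincreasing in the second. It is positive exactly when $i\ge1$ and $j\le K-1$.
\item[(H3)] $b(i,j)-b(j,i)=b(i,0)-b(j,0)$ for all $i,j$. Moreover, there is $w\colon E\to\,]0,+\infty[$ such that, for $i\ge1$ and $j\le K-1$,
\[
w(i)\,w(j)\,b(i,j)=w(i-1)\,w(j+1)\,b(j+1,i-1).
\]
\end{description}
Conditions \textbf{(H2)} and \textbf{(H3)} are those of~\cite{Coc}. They hold for $b(i,j)=i(K-j)$ and $w(i)=\binom Ki$, which for $K=1$ is the asymmetric simple exclusion process. Throughout, $n>2\max_{z\in\supp p}|z|$. The letter $C$ denotes positive constants depending only on $d,K,p,b,w$, while $C_T$ may depend also on $T$.

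The probabilities on $E$ proportional to $w(i)\zeta^i$ increase stochastically with $\zeta>0$. We label them $\pi_c$, where $c\in\,]0,K[$ is the mean, and add $\pi_0=\delta_0$ and $\pi_K=\delta_K$. The monotone coupling gives
\begin{equation}\label{eq:pi}
|\pi_c-\pi_{c'}|\le2\,|c-c'| ,
\end{equation}
where on the left $|\cdot|$ is the $\ell^1$ norm on $\R^E$. For a profile $a$, let $\nu_a=\bigotimes_x\pi_{a(x)}$. For $u\colon\T^d\to[0,K]$, we write $\nu_u$ for $\nu_{\bar u}$. The flux in~\eqref{eq:cl} is
\[
f(c)=\sum_{i,j}\pi_c(i)\,\pi_c(j)\,b(i,j).
\]
It is analytic on $[0,K]$, endpoints included, as one sees by using $\zeta$ or $1/\zeta$ as a parameter. It vanishes only at $0$ and $K$, so it is not affine. Let $k$ be the largest multiplicity of a zero of $f''$ in $[0,K]$, with $k=0$ if there is none, and set $q=2k+4$. Then
\begin{equation}\label{eq:nonlin}
\int_c^{c'}\!\!\int_c^{c'}\big(f'(s)-f'(s')\big)^2\,ds\,ds'\ge C^{-1}|c-c'|^q
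\qquad\text{for all }c,c'\in[0,K].
\end{equation}
Indeed, $\max_{2\le j\le k+2}|f^{(j)}|$ is bounded away from zero. For short intervals, \eqref{eq:nonlin} then follows from Taylor's formula and the equivalence of norms on polynomials of degree at most $k+1$ modulo constants. For the other intervals it follows by compactness. Our exponent is
\begin{equation}\label{eq:gamma}
\gamma=\frac{d-2}{6(d+2)}\quad\text{if }d\ge3,\qquad\qquad
\gamma=\frac1{12(q+3)}\quad\text{if }d=2 .
\end{equation}

\begin{definition}
For two laws $\mu,\mu'$ on configurations, $W(\mu,\mu')$ is the minimum of $\E\|\eta-\eta'\|_1$ over all pairs $(\eta,\eta')$ with marginals $\mu$ and $\mu'$.
\end{definition}

\noindent Thus $W$ is the least expected number of discrepancies per site. The means of $\mu$ and $\mu'$ differ in $L^1$ by at most $W(\mu,\mu')$, and $W(\nu_a,\nu_{a'})=\|a-a'\|_1$.

Set $\Theta(c,c')=f(c\vee c')-f(c\wedge c')$, a symmetric Lipschitz function. We use the following classical facts, see~\cite{Kru} and~\cite[Chapter~6]{Daf}.

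\begin{theorem}[Kru\v zkov]\label{thm:kru}
For every measurable $u_o\colon\T^d\to[0,K]$, problem~\eqref{eq:cl} has a unique entropy solution $u(t)=S_tu_o$. It takes values in $[0,K]$, and $S$ is a continuous semigroup of $L^1$ contractions. For $c\in[0,K]$, $t\ge0$ and any nonnegative $\chi\in C^1(\T^d)$,
\begin{equation}\label{eq:kru}
\int\chi\,|u(t)-c|\le\int\chi\,|u_o-c|+\int_0^t\!\!\int\Theta\big(u(s),c\big)\,m\cdot\nabla\chi\;ds .
\end{equation}
Moreover, $\tv(u(t))\le\tv(u_o)$ and $\|u(t)-u(s)\|_1\le C|t-s|\,\tv(u_o)$.
\end{theorem}

\subsection{Total Variation and Distance from Product Measures}

For a profile $a$, let $M_ta$ be the mean of $\eta_t$ when $\eta_0$ has law $\nu_a$. The family $M_t$ is not a semigroup, because the dynamics creates correlations. The third estimate below shows that these correlations are weak.

\begin{theorem}\label{thm:tv}
Let \textbf{(H1)}--\textbf{(H3)} hold. For a profile $a$, set $\mu_t=\nu_aP_t$ and $\rho_t=M_ta$. Then, for all $s,t,T\ge0$,
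\begin{gather}
\tv(\rho_t)\le\tv(a),\label{eq:tv1}\\
W(\mu_t,\mu_s)\le C\,|t-s|\,\tv(a),\label{eq:tv2}\\
\int_0^TW(\mu_t,\nu_{\rho_t})\,dt\le C_T\big(1+\tv(a)\big)\,n^{-3\gamma}.\label{eq:tv3}
\end{gather}
\end{theorem}

\noindent Estimate~\eqref{eq:tv1} is a direct consequence of the basic coupling. The substance of the theorem is~\eqref{eq:tv3}, whose proof does not use the solution of~\eqref{eq:cl}.

\subsection{Rate of Convergence to the Entropy Solution}

\begin{theorem}\label{thm:rate}
Let \textbf{(H1)}--\textbf{(H3)} hold and let $\gamma$ be as in~\eqref{eq:gamma}. Let $u$ be the entropy solution to~\eqref{eq:cl} with datum $u_o\colon\T^d\to[0,K]$ of bounded variation. Then, for every initial law $\mu_o$ and every $T>0$,
\begin{equation}\label{eq:rate}
\sup_{t\in[0,T]}W\big(\mu_oP_t,\nu_{u(t)}\big)\le W(\mu_o,\nu_{u_o})+C_T\big(1+\tv(u_o)\big)\,n^{-\gamma}.
\end{equation}
\end{theorem}

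\noindent We add three comments.
\begin{enumerate}
\item For the exclusion process, $f(u)=u(1-u)$ and $q=4$. Hence $\gamma=1/84$ for $d=2$ and $\gamma=1/30$ for $d=3$, while $\gamma\to1/6$ as $d\to\infty$.
\item Assume only that $\|u_o(\cdot+z)-u_o\|_1\le A|z|^\sigma$ for some $\sigma\in\,]0,1]$. Then~\eqref{eq:rate} holds with last term $C_T(1+A)\,n^{-\sigma\gamma}$. To see this, mollify $u_o$ at scale $n^{-\gamma}$ and use that $S_t$ is a contraction.
\item The exponent in~\eqref{eq:rate} cannot exceed $1/2$ in general. Take the exclusion process with $p=1$ on $\{e_1,\pm e_2,\dots,\pm e_d\}$, and let $u_o$ be the indicator function of $\{0\le x_2<1/2\}$. Then $u(t)=u_o$. On the other hand, $M_t\bar u_o$ depends only on $x_2$ and solves the discrete heat equation with diffusivity $1/n$, so that its distance from $u_o$ has order $n^{-1/2}$.
\end{enumerate}

\section{Application to Local Equilibrium and Specific Entropy}\label{sec:appl}

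Let $G\colon E^{\Z^d}\to\R$ depend on finitely many coordinates. We set $G_x(\eta)=G\big((\eta(x+z/n))_{z\in\Z^d}\big)$ for $x\in\T_n$, and we denote by $\widehat G(c)$ the expectation of $G$ under $\pi_c^{\otimes\Z^d}$. Let $\Ent$ be the Shannon entropy, and let $\omega^\lambda$ be the uniform density on the cube of side $\lambda$ centred at $0$.

\begin{theorem}
In the setting of Theorem~\ref{thm:rate}, let $\eta_0$ have law $\nu_{u_o}$ and set $V=1+\tv(u_o)$. For all $t\in[0,T]$ and $\lambda\in[1/n,1]$,
\begin{gather*}
\int\big|\E\,G_x(\eta_t)-\widehat G(u(t,x))\big|\,dx\le C_{T,G}\,V\,n^{-\gamma},\\
\E\,\|\omega^\lambda*\eta_t-u(t)\|_1\le C_T\,V\big(n^{-\gamma}+\lambda+(n\lambda)^{-d/2}\big),\\
\Big|\,n^{-d}\,\Ent(\eta_t)-\int\Ent(\pi_{u(t,x)})\,dx\,\Big|\le C_T\,V\,n^{-\gamma}\log n .
\end{gather*}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:rate}, we can couple $\eta_t$ with a configuration $\eta'$ of law $\nu_{u(t)}$ so that $\E\|\eta_t-\eta'\|_1\le C_TVn^{-\gamma}$. In the first two estimates we may therefore replace $\eta_t$ by $\eta'$. The first one then follows from~\eqref{eq:pi} and~\eqref{eq:bv}. The second follows from~\eqref{eq:bv} and the independence of the sites, which gives $\E\|\omega^\lambda*(\eta'-\E\eta')\|_2^2\le C(n\lambda)^{-d}$.

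If $X$ and $Y$ take values in $E$, Fano's inequality gives
\[
\Ent(X\mid Y)\le C\big(\E|X-Y|\,\log n+1/n\big).
\]
Summing over the sites, we obtain $|\Ent(\eta_t)-\Ent(\eta')|\le C_TVn^{d-\gamma}\log n$. The same inequality yields $|\Ent(\pi_c)-\Ent(\pi_{c'})|\le C(|c-c'|\log n+1/n)$. Since $\eta'$ has a product law, \eqref{eq:bv} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:tv}}\label{sec:tv}

For $\eps\in[1/n,+\infty]$, a \emph{weight of width $\eps$} is a positive function $\theta$ on $\T_n$ such that $\theta(x)\le e^{|x-y|/\eps}\theta(y)$ for all $x,y$. Here $|x-y|$ is the distance on the torus. A function $F$ of the configuration is \emph{$\theta$-Lipschitz} if $|F(\eta)-F(\eta')|\le\int\theta\,|\eta-\eta'|$ for all $\eta,\eta'$.

\begin{lemma}\label{lem:coupling}
Two copies of the process can be coupled so that their order is preserved and $\|\eta_t-\eta'_t\|_1$ is nonincreasing. In particular, $M_t$ is order preserving and $W(\mu P_t,\mu'P_t)\le W(\mu,\mu')$. If $\theta$ has width $\eps$ and $F$ is $\theta$-Lipschitz, then $P_tF$ is $e^{Ct/\eps}\theta$-Lipschitz.
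\end{lemma}

\begin{proof}
Attach to each pair $(x,z)$ a Poisson clock of rate $n\,p(z)\max b$. At each ring, draw $U$ uniformly in $[0,\max b]$. Each copy moves a particle from $x$ to $y=x+z/n$ if its own rate $b(\eta(x),\eta(y))$ exceeds $U$.

The resulting map $\Gamma$ on the pair of values $(i,j)$ preserves $i+j$. It also preserves the order. Indeed, if $(i,j)\le(i',j')$, the order of the first components could be lost only when $i=i'$, and in that case $b(i,j)\ge b(i',j')$. The second components are treated similarly. Hence $|\Gamma\xi-\Gamma\xi'|\le\Gamma(\xi\vee\xi')-\Gamma(\xi\wedge\xi')$ componentwise. Adding the two components, we see that $\Gamma$ does not increase the $\ell^1$ distance.

Since $\theta(y)/\theta(x)=1+O(1/(n\eps))$, one ring increases $\int\theta|\eta-\eta'|$ by at most $C(n\eps)^{-1}\int_{Q_x\cup Q_y}\theta|\eta-\eta'|$. Summing over the clocks and applying Gronwall's lemma gives the last statement.
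\end{proof}

\begin{lemma}\label{lem:inv}
Let $\theta$ have width $\eps$ and let $F$ be $\theta$-Lipschitz. For every profile $a$ and every $t\le\eps$,
\[
\Big|\int P_tF\,d\nu_a-\int F\,d\nu_a\Big|\le C\,t\int\theta\,|\nabla_na| .
\]
In particular, $\nu_a$ is invariant when $a$ is constant.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:coupling}, it suffices to prove that $|\int\cL F\,d\nu_a|\le C\int\theta|\nabla_na|$ and to apply this to $P_sF$ for $s\le t$.

Fix $x$ and $y=x+z/n$ with $z\in\supp p$. Let $F(i,j)$ be the $\nu_a$-average of $F$ over the other sites when $(\eta(x),\eta(y))=(i,j)$. Its oscillation is at most $Cn^{-d}\theta(x)$. Write $b_0(i)=b(i,0)$, let $\pi_c(b_0)$ be its mean, and define
\begin{align*}
A(c,c')=\sum_{i,j}\pi_c(i)\pi_{c'}(j)\Big\{&b(i,j)\big[F(i-1,j+1)-F(i,j)\big]\\
&-\big[b_0(j)-\pi_{c'}(b_0)-b_0(i)+\pi_c(b_0)\big]F(i,j)\Big\}.
\end{align*}
The second condition in \textbf{(H3)} gives
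\[
\sum_{i,j}\pi_c(i)\pi_c(j)\,b(i,j)F(i-1,j+1)=\sum_{i,j}\pi_c(i)\pi_c(j)\,b(j,i)F(i,j),
\]
and the first one then yields $A(c,c)=0$. Moreover, $A$ does not change when a constant is added to $F$. By~\eqref{eq:pi}, $|A(c,c')|\le Cn^{-d}\theta(x)|c-c'|$.

Take $c=a(x)$ and $c'=a(y)$. The contribution of $(x,z)$ to $\int\cL F\,d\nu_a$ is $n\,p(z)$ times
\[
\mathrm{Cov}_{\nu_a}\big(b_0(\eta(y)),F\big)-\mathrm{Cov}_{\nu_a}\big(b_0(\eta(x)),F\big)+O\big(n^{-d}\theta(x)\,|a(x)-a(y)|\big).
\]
The covariances cancel in the sum over $x$. The remainders add up to at most $C\int\theta|\nabla_na|$, because the values of $\theta$ at bounded lattice distance are comparable.
\end{proof}

In the rest of this section, $\eta=\eta_t$ has law $\mu_t=\nu_aP_t$ and $\rho_t=M_ta$.

\begin{lemma}\label{lem:var}
For every $\omega\in L^2(\T^d)$,
\[
\E\,\|\omega*(\eta_t-\rho_t)\|_2^2\le C\,(1+nt)\,n^{-d}\,\|\omega\|_2^2 .
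\]
\end{lemma}

\begin{proof}
Consider the $L^2$-valued function $F(\eta)=\omega*\eta$. By Young's inequality and Lemma~\ref{lem:coupling},
\[
\|P_sF(\eta)-P_sF(\eta')\|_2\le\|\omega\|_2\,\|\eta-\eta'\|_1\qquad\text{for all }s\ge0 .
\]
Thus the martingale $s\mapsto P_{t-s}F(\eta_s)$ has jumps of norm at most $2n^{-d}\|\omega\|_2$. They occur at total rate at most $Cn^{d+1}$, so its increment on $[0,t]$ has mean square at most $Ctn^{1-d}\|\omega\|_2^2$. Its initial value $P_tF(\eta_0)$ is a function of $n^d$ independent variables, each of which can change it by at most $Kn^{-d}\|\omega\|_2$. By the Efron--Stein inequality, its variance is at most $Cn^{-d}\|\omega\|_2^2$.
\end{proof}

Let $\nu$ be the invariant measure $\nu_{K/2}$ and let $\psi=(d\mu_t/d\nu)^{1/2}$. For $x\ne y$, let $\Pi_{xy}$ be the conditional expectation under $\nu$ given $\eta(x)+\eta(y)$ and the values at all other sites. Set $D_{xx}=0$ and
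\[
D_{xy}=\|\psi-\Pi_{xy}\psi\|_{L^2(\nu)}^2\le1,\qquad
\cD=\cD(t)=n^{-d}\sum_{x}\sum_{z\in\supp p}D_{x,x+z/n}.
\]

\begin{lemma}\label{lem:ent}
We have $\int_0^\infty\cD\,dt\le C/n$ and, for all $z\in\Z^d$,
\begin{equation}\label{eq:path}
n^{-d}\sum_xD_{x,x+z/n}\le C\,|z|^2\,\cD .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\psi>0$, by mixing the initial law with a small multiple of $\nu$ and passing to the limit. The entropy $H=\int\psi^2\log\psi^2\,d\nu$ lies in $[0,Cn^d]$, and $H'=\int\psi^2\cL\log\psi^2\,d\nu$. Use the inequality $r^2\log(s^2/r^2)\le s^2-r^2-(s-r)^2$ and the invariance of $\nu$. Writing $y=x+z/n$, we get
\[
H'\le-n\sum_{x,z}p(z)\int b\big(\eta(x),\eta(y)\big)\big[\psi(\eta^{x\to y})-\psi(\eta)\big]^2d\nu\le-C^{-1}n^{d+1}\cD .
\]
The last step is the Poincar\'e inequality on each of the finitely many sets $\{(i,j)\in E^2\colon i+j=\text{const}\}$, which are connected by jumps of positive rate. This proves the first claim.

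Let $x,y',y$ be distinct, and let $\sigma$ exchange the values at $y'$ and $y$. It preserves $\nu$ and leaves $\Pi_{y'y}\psi$ unchanged, so that $\|\psi\circ\sigma-\psi\|_{L^2(\nu)}\le2\sqrt{D_{y'y}}$. Moreover, $(\Pi_{xy}\psi)\circ\sigma=\Pi_{xy'}(\psi\circ\sigma)$. Hence
\[
\sqrt{D_{xy}}\le\sqrt{D_{xy'}}+2\sqrt{D_{y'y}} ,
\]
and this is trivial if two of the sites coincide. By \textbf{(H1)}, $z$ is a sum of at most $C|z|$ elements of $\pm\supp p$. Iterating along the corresponding path and using Minkowski's inequality in $x$, we obtain~\eqref{eq:path}.
\end{proof}

\begin{lemma}\label{lem:ibp}
If $|G|\le1$, $\Pi_{xy}G=0$ and $|F-\Pi_{xy}F|\le\kappa$, then
\begin{equation}\label{eq:ibp}
|\E[FG]|\le2\sqrt{D_{xy}}\,(\E F^2)^{1/2}+3\kappa .
\end{equation}
Consequently, let $F=\sum_l\beta_lG_l$, where $|G_l|\le1$, $\Pi_{x_ly_l}G_l=0$ and $|F-\Pi_{x_ly_l}F|\le\kappa$ for every $l$. Then, with $A=\sum_l|\beta_l|$,
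\begin{equation}\label{eq:square}
\E F^2\le4A\sum_l|\beta_l|\,D_{x_ly_l}+6A\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Write $\Pi=\Pi_{xy}$. Since $\int(\Pi F)\,G\,(\Pi\psi)^2d\nu=0$, we have
\[
\E[FG]=\E[(F-\Pi F)G]+\int(\Pi F)\,G\,(\psi-\Pi\psi)(\psi+\Pi\psi)\,d\nu .
\]
The first term is at most $\kappa$ in absolute value. Since $(\Pi F)(\Pi\psi)=\Pi\big((\Pi F)\psi\big)$, the second is at most
\[
2\sqrt{D_{xy}}\,\|(\Pi F)\psi\|_{L^2(\nu)}\le2\sqrt{D_{xy}}\big((\E F^2)^{1/2}+\kappa\big).
\]
This gives~\eqref{eq:ibp}. For~\eqref{eq:square}, apply~\eqref{eq:ibp} to each term of $\E F^2=\sum_l\beta_l\E[FG_l]$ and use the inequalities of Young and Cauchy--Schwarz.
\end{proof}

Note that $\Pi_{xy}G=0$ whenever $G$ changes sign under the exchange of $\eta(x)$ and $\eta(y)$.

Fix a smooth probability density $\phi$ with compact support in $]-2,-1[^d$, and let $\phi_\lambda=\lambda^{-d}\phi(\cdot/\lambda)$. For $1\le\ell\le n/10$ and $\lambda=\ell/n$, define for $y\in\T^d$
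\[
\alpha_x(y)=\int_{Q_x}\phi_\lambda(y-y')\,dy',\qquad
\hat\pi(y)=\sum_x\alpha_x(y)\,\delta_{\eta(x)},\qquad
v=\phi_\lambda*\eta .
\]
Then $\sum_x\alpha_x=1$ and $0\le\alpha_x\le C\ell^{-d}$. The local empirical law $\hat\pi(y)$ is a probability on $E$ with mean $v(y)$.

\begin{lemma}\label{lem:block}
For $z\in\supp p$, let $j_z=\sum_x\alpha_x\,b\big(\eta(x),\eta(x+z/n)\big)$. Then
\begin{gather}
\E\int|\hat\pi-\pi_v|^2+\E\,\|j_z-f(v)\|_2^2\le C\,(\ell^2\cD+\ell^{-d}),\label{eq:block}\\
\E\,\|\nabla v\|_2^2\le C\,n^2\,(\cD+\ell^{-d-2}).\label{eq:grad}
\end{gather}
\end{lemma}

\begin{proof}
Set $r(i)=\hat\pi(i)/w(i)$. For $i\ge1$ and $j\le K-1$,
\[
r(i)r(j)-r(i-1)r(j+1)=\sum_{x\ne x'}\alpha_x\alpha_{x'}G_{xx'}+O(\ell^{-d}),
\]
where
\[
G_{xx'}=\frac{\mathbf 1_{\{\eta(x)=i,\ \eta(x')=j\}}}{w(i)\,w(j)}-\frac{\mathbf 1_{\{\eta(x)=i-1,\ \eta(x')=j+1\}}}{w(i-1)\,w(j+1)}
\]
is bounded and satisfies $\Pi_{xx'}G_{xx'}=0$. Changing $\eta$ at two sites changes the sum by $O(\ell^{-d})$. The integral $\int\alpha_x\alpha_{x'}\,dy$ depends only on $x-x'$ and vanishes for $|x-x'|>C\lambda$, so~\eqref{eq:path} gives $\int\sum_{x,x'}\alpha_x\alpha_{x'}D_{xx'}\,dy\le C\ell^2\cD$. By~\eqref{eq:square}, the defect
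\[
\mathfrak d=\max_{i\ge1,\ j\le K-1}|r(i)r(j)-r(i-1)r(j+1)|
\]
satisfies $\E\int\mathfrak d^2\le C(\ell^2\cD+\ell^{-d})$.

We claim that $|\hat\pi-\pi_v|\le C\mathfrak d$. Let $j$ maximize $r$, so that $r(j)\ge C^{-1}$. If $j<K$, set $\zeta=r(j+1)/r(j)\le1$. Then $|r(i)-\zeta r(i-1)|\le C\mathfrak d$ for all $i\ge1$, whence $|\hat\pi(i)-r(0)w(i)\zeta^i|\le C\mathfrak d$. After normalization, $|\hat\pi-\pi_c|\le C\mathfrak d$ for some $c$. If $j=K$, the same argument applies with the order of $E$ reversed. Comparing the means gives $|c-v|\le C\mathfrak d$, and the claim follows from~\eqref{eq:pi}.

Next,
\[
j_z-\sum_{i,j}\hat\pi(i)\hat\pi(j)b(i,j)=\sum_{x,x'}\alpha_x\alpha_{x'}\Big[b\big(\eta(x),\eta(x+z/n)\big)-b\big(\eta(x),\eta(x')\big)\Big].
\]
The terms with $x'=x$ add up to $O(\ell^{-d})$, and those with $x'=x+z/n$ vanish. In every other term, the bracket changes sign under the exchange of the values at $x+z/n$ and $x'$. Hence~\eqref{eq:square} and~\eqref{eq:path} apply as before. Together with the bound on $\hat\pi-\pi_v$, this proves~\eqref{eq:block}.

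Finally,
\[
n^{-1}\partial_iv=\sum_x\beta_x\big(\eta(x)-\eta(x-e_i/n)\big),
\]
where $n\beta_x(y)$ is the integral of $\phi_\lambda(y-\cdot)$ over the face between the two cells. We have $\beta_x\ge0$, $\sum_x\beta_x\le C$ and $\int\beta_x\,dy=n^{-d}$. Redistributing the particles between two neighbouring sites changes $n^{-1}\partial_iv$ by at most $Cn^{-2}\|\nabla^2\alpha_x\|_\infty\le C\ell^{-d-2}$. So~\eqref{eq:square} and~\eqref{eq:path} give~\eqref{eq:grad}.
\end{proof}

The next result turns information on block averages into a coupling of the entire configuration with a product measure.

\begin{proposition}\label{prop:seq}
For $1\le\ell\le n/10$,
\[
W(\mu_t,\nu_{\rho_t})\le C\Big(\ell\sqrt{\cD}+\ell^{-d/2}+\ell/n+\E\,\|v-\rho_t\|_1\Big).
\]
\end{proposition}

\begin{proof}
Represent the sites in $[0,1[^d$ and order them lexicographically. Let $\mathcal F_x$ be generated by the values of $\eta$ at the sites that precede $x$, and let $\mathfrak p_x=\E[\delta_{\eta(x)}\mid\mathcal F_x]$. Construct $(\eta,\eta')$ one site at a time, using at $x$ an optimal coupling of $\mathfrak p_x$ and $\pi_{\rho_t(x)}$. Then $\eta$ has law $\mu_t$ and $\eta'$ has law $\nu_{\rho_t}$, so that
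\begin{equation}\label{eq:marton}
W(\mu_t,\nu_{\rho_t})\le K\,n^{-d}\sum_x\E\,|\mathfrak p_x-\pi_{\rho_t(x)}| .
\end{equation}
Let $x'$ come after $x$, and let $G=\mathbf 1_{\{\eta(x)=i\}}-\mathbf 1_{\{\eta(x')=i\}}$. The sign $F$ of $\E[G\mid\mathcal F_x]$ depends neither on $\eta(x)$ nor on $\eta(x')$. Thus~\eqref{eq:ibp} applies with $\kappa=0$, and summing over $i$ we get
\[
\E\,\big|\E[\delta_{\eta(x)}-\delta_{\eta(x')}\mid\mathcal F_x]\big|\le C\sqrt{D_{xx'}} .
\]
Assume that $x_1<1-3\lambda$ and $y\in Q_x$. By the choice of the support of $\phi$, every $x'$ with $\alpha_{x'}(y)>0$ comes after $x$. Therefore
\[
\E\,|\mathfrak p_x-\pi_{\rho_t(x)}|\le C\sum_{x'}\alpha_{x'}(y)\sqrt{D_{xx'}}+\E\,|\hat\pi(y)-\pi_{v(y)}|+2\,\E\,|v(y)-\rho_t(x)| .
\]
Integrate over $y\in Q_x$, sum over $x$, and use~\eqref{eq:path} and~\eqref{eq:block}. The remaining sites contribute at most $C\lambda$ to~\eqref{eq:marton}.
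\end{proof}

In the plane we need one more estimate. For $0<L\le1$ and a function $g$ on $\T^2$, let
\[
\cA g(y)=\frac1{2L}\int_{-L}^Lg(y-rm)\,dr .
\]

\begin{lemma}\label{lem:plane}
Let $d=2$ and $\ell=n^{1/4}$, with $n$ large. Then
\[
\int_0^T\E\,\|v-\cA v\|_q^q\,dt\le C_T\,L\,n^{1/4},\qquad\qquad
\int_0^T\E\,\|\nabla v\|_2^2\,dt\le C_T\,n .
\]
\end{lemma}

\begin{proof}
The second bound follows from~\eqref{eq:grad} and Lemma~\ref{lem:ent}.

A jump from $x$ to $x+z/n$ changes $v$ by $\alpha_x(\cdot-z/n)-\alpha_x$. Hence $\cL v=-\dv\big(m\,f(v)+R\big)$, where
\[
m\,f(v)+R=\sum_zp(z)\,z\int_0^1j_z(\cdot-sz/n)\,ds .
\]
We have $|\nabla j_z|\le C/\lambda$, so the shifts change $j_z$ by at most $C/\ell$. By~\eqref{eq:block} and Lemma~\ref{lem:ent},
\begin{equation}\label{eq:R}
\int_0^T\E\,\|R\|_2^2\,dt\le C_T\,(\ell^2/n+\ell^{-2})\le C_T\,n^{-1/2}.
\end{equation}

Introduce
\[
\cI g(y)=\frac12\int_{-L}^L\operatorname{sgn}(r)\Big(1-\frac{|r|}L\Big)g(y-rm)\,dr,\qquad
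\cQ(v)=\int f(v)\,\cI v .
\]
The operator $\cI$ is antisymmetric and commutes with derivatives. Its norm on $L^2$ and on $L^\infty$ is at most $L$, and $m\cdot\nabla\cI g=g-\cA g$. In particular, $|\cQ|\le CL$. If $v$ and $v+e$ take values in $[0,K]$, then
\[
\Big|\cQ(v+e)-\cQ(v)-\int Y\,e\Big|\le C\,L\,\|e\|_2^2,
\qquad\text{where}\quad Y=f'(v)\,\cI v-\cI f(v).
\]
For a single jump, $\|e\|_2^2\le Cn^{-2}\ell^{-4}=Cn^{-3}$, and the total jump rate is at most $Cn^3$. Since $\|\nabla Y\|_2\le CL\|\nabla v\|_2$, we obtain
\begin{equation}\label{eq:LQ}
\cL\cQ\ge-\int Y\,m\cdot\nabla f(v)-C\,L\,\|R\|_2\,\|\nabla v\|_2-C\,L .
\end{equation}
Let $\mathfrak g$ be a primitive of $(f')^2$ and write $\Delta_rg=g-g(\cdot-rm)$. Integrating by parts,
\begin{align*}
-\int Y\,m\cdot\nabla f(v)
&=\int\mathfrak g(v)\,(v-\cA v)-\int f(v)\,\big(f(v)-\cA f(v)\big)\\
&=\frac1{4L}\int_{-L}^L\int\Big[\Delta_r\mathfrak g(v)\,\Delta_rv-\big(\Delta_rf(v)\big)^2\Big]\,dy\,dr .
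\end{align*}
The bracket is one half of the left hand side of~\eqref{eq:nonlin}, with $c=v(y)$ and $c'=v(y-rm)$. By Jensen's inequality, the whole expression is therefore at least $C^{-1}\|v-\cA v\|_q^q$.

Take expectations in~\eqref{eq:LQ} and integrate over $[0,T]$. By Dynkin's formula, the left hand side is at most $CL$. By~\eqref{eq:R} and the second bound of the lemma, the term containing $R$ is at most $C_TLn^{1/4}$. This proves the first bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tv}]
The dynamics commutes with lattice translations. Hence the translate of $\mu_t$ by $e_i/n$ is the law of the process started from the translated profile. Lemma~\ref{lem:coupling} gives
\[
\|\rho_t(\cdot+e_i/n)-\rho_t\|_1\le\|a(\cdot+e_i/n)-a\|_1 ,
\]
and~\eqref{eq:tv1} follows by summing over $i$.

Lemma~\ref{lem:inv} with $\theta=1$ and $\eps=+\infty$, together with the Kantorovich--Rubinstein duality, gives $W(\nu_aP_t,\nu_a)\le Ct\,\tv(a)$. Since $P_s$ does not increase $W$, we obtain~\eqref{eq:tv2}.

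To prove~\eqref{eq:tv3} we may assume that $n$ is large, since $W\le K$. Set $\delta=n^{-3\gamma}$. If $\omega$ is a probability density supported in a ball $B(0,r)$, then Lemma~\ref{lem:var}, \eqref{eq:bv} and~\eqref{eq:tv1} give, for $t\le T$,
\begin{equation}\label{eq:conc}
\E\,\|\omega*\eta_t-\rho_t\|_1\le C_T\big(n^{1-d}\|\omega\|_\infty\big)^{1/2}+r\,\tv(a).
\end{equation}
Moreover, Proposition~\ref{prop:seq} and Lemma~\ref{lem:ent} yield
\begin{equation}\label{eq:reduce}
\int_0^TW(\mu_t,\nu_{\rho_t})\,dt\le C_T\Big(\frac{\ell}{\sqrt n}+\ell^{-d/2}\Big)+C\int_0^T\E\,\|v-\rho_t\|_1\,dt .
\end{equation}

Let $d\ge3$. Choose $\ell=n^{2/(d+2)}$, so that $\ell/\sqrt n=(n\ell^{-d})^{1/2}=\delta$. By~\eqref{eq:conc} with $\omega=\phi_\lambda$, we have $\E\|v-\rho_t\|_1\le C_T\,\delta\,(1+\tv(a))$. Now~\eqref{eq:reduce} gives~\eqref{eq:tv3}.

Let $d=2$, so that $\delta^{q+3}=n^{-1/4}$. Choose
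\[
\ell=n^{1/4},\qquad L=\delta^q\,n^{-1/4},\qquad \beta=\delta\,n^{-1/2},\qquad
\omega=(\cA\phi_\beta)*\phi_\lambda .
\]
The first term on the right of~\eqref{eq:reduce} is at most $C_T\delta$. We have $\lambda\le\beta\le L\le\delta$, so $\omega$ is supported in $B(0,CL)$. Since $m\ne0$,
\[
\|\omega\|_\infty\le\|\cA\phi_\beta\|_\infty\le\frac{C}{L\beta}=C\,n\,\delta^2 .
\]
Finally, $\omega*\eta=\cA(\phi_\beta*v)$, whence
\[
\|v-\rho_t\|_1\le\|v-\cA v\|_q+C\beta\,\|\nabla v\|_2+\|\omega*\eta-\rho_t\|_1 .
\]
Take expectations and integrate in time. By Lemma~\ref{lem:plane}, the first two terms give at most $C_T(Ln^{1/4})^{1/q}+C_T\beta\sqrt n\le C_T\delta$. By~\eqref{eq:conc}, the third gives at most $C_T\,\delta\,(1+\tv(a))$. Inserting these bounds in~\eqref{eq:reduce} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:rate}}\label{sec:rate}

Fix a smooth probability density $\omega_1$ supported in the unit ball. For $\eps\le1/4$, set $\omega_\eps=\eps^{-d}\omega_1(\cdot/\eps)$ and
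\[
\Lambda(a,u)=\iint\omega_\eps(x-y)\,|a(x)-u(y)|\,dx\,dy .
\]
By~\eqref{eq:bv},
\begin{equation}\label{eq:Lambda}
\big|\Lambda(a,u)-\|a-u\|_1\big|\le\eps\,\tv(u),\qquad
|\Lambda(a,u)-\Lambda(a',u)|\le\|a-a'\|_1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
By Lemma~\ref{lem:coupling} and the triangle inequality, we may assume that $\mu_o=\nu_{u_o}$. We may also assume that $n$ is large. Set
\[
\mu_t=\mu_oP_t,\qquad\rho_t=M_t\bar u_o,\qquad
\Delta(t)=W(\mu_t,\nu_{\rho_t}),\qquad V=1+\tv(u_o),
\]
and choose $\eps=n^{-\gamma}$ and $h=\eps^2$. Averaging over $t_0\in[0,h]$ and using~\eqref{eq:tv3}, we find $t_0$ such that the times $t_k=t_0+kh$ satisfy
\begin{equation}\label{eq:good}
\sum_{k\ge0\colon t_k\le T}\Delta(t_k)\le\frac1h\int_0^T\Delta(t)\,dt\le C_T\,V\,\eps .
\end{equation}
The profile $\rho_{t_{k+1}}$ is the mean of $\mu_{t_k}P_h$, while $M_h\rho_{t_k}$ is the mean of $\nu_{\rho_{t_k}}P_h$. By Lemma~\ref{lem:coupling},
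\[
\|\rho_{t_{k+1}}-M_h\rho_{t_k}\|_1\le\Delta(t_k).
\]
By~\eqref{eq:tv1} and Theorem~\ref{thm:kru}, both $\rho_{t_k}$ and $u(t_k)$ have total variation at most $V$. Lemma~\ref{lem:step} below and~\eqref{eq:Lambda} therefore give
\[
\Lambda\big(\rho_{t_{k+1}},u(t_{k+1})\big)\le\Lambda\big(\rho_{t_k},u(t_k)\big)+\Delta(t_k)+C\,V\,\frac{h^2}{\eps}.
\]
At the first time, \eqref{eq:bv}, \eqref{eq:tv2} and Theorem~\ref{thm:kru} give $\|\rho_{t_0}-u(t_0)\|_1\le CV(h+1/n)$. There are at most $T/h$ steps. Summing them and using~\eqref{eq:Lambda} and~\eqref{eq:good}, we obtain $\|\rho_{t_k}-u(t_k)\|_1\le C_TV\eps$ whenever $t_k\le T$. Since taking cell averages does not increase the $L^1$ norm,
\[
W\big(\mu_{t_k},\nu_{u(t_k)}\big)\le\Delta(t_k)+\|\rho_{t_k}-u(t_k)\|_1\le C_T\,V\,\eps .
\]
The function $t\mapsto W(\mu_t,\nu_{u(t)})$ vanishes at $0$. It is $CV$-Lipschitz by~\eqref{eq:tv2} and Theorem~\ref{thm:kru}. Every $t\in[0,T]$ is within $h$ of $0$ or of some $t_k\le T$, so~\eqref{eq:rate} follows.
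\end{proof}

It remains to compare one step of the mean evolution with one step of the conservation law. The estimate in the first lemma is local, which will allow the constant in Kru\v zkov's entropy to depend on $y$.

\begin{lemma}\label{lem:cons}
Let $1/n\le h\le\eps\le1/4$ and $y\in\T^d$. Set $\chi=\omega_\eps(\cdot-y)$ and $\theta_y(x)=\eps^{-d-1}e^{-|x-y|/\eps}$ for $x\in\T_n$. For every profile $a$,
\[
\Big|\int\chi\,(M_ha-a)-h\int f(a)\,m\cdot\nabla\chi\Big|\le C\,h^2\int\theta_y\,|\nabla_na| .
\]
\end{lemma}

\begin{proof}
The generator applied to $\int\chi\,\eta$ is
\[
F(\eta)=\sum_zp(z)\int n\big[\chi(x+z/n)-\chi(x)\big]\,b\big(\eta(x),\eta(x+z/n)\big)\,dx .
\]
The weight $\theta_y$ has width $\eps$, and $F$ is $C\theta_y$-Lipschitz. By Lemma~\ref{lem:inv},
\[
\int\chi\,(M_ha-a)=\int_0^h\!\!\int P_sF\,d\nu_a\,ds=h\int F\,d\nu_a+O\Big(h^2\int\theta_y|\nabla_na|\Big).
\]
By~\eqref{eq:pi}, the $\nu_a$-expectation of $b(\eta(x),\eta(x+z/n))$ differs from $f(a(x))$ by at most $C|a(x+z/n)-a(x)|$. Furthermore,
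\[
\int n\big[\chi(x+z/n)-\chi(x)\big]f(a(x))\,dx=\int_0^1\!\!\int z\cdot\nabla\chi(x)\,f\big(a(x-sz/n)\big)\,dx\,ds .
\]
Hence $\int F\,d\nu_a$ differs from $\int f(a)\,m\cdot\nabla\chi$ by at most $Cn^{-1}\int\theta_y|\nabla_na|$. Since $1/n\le h$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:step}
Let $1/n\le h\le\eps\le1/4$. For every profile $a$ and every $u\colon\T^d\to[0,K]$ of bounded variation,
\[
\Lambda(M_ha,S_hu)\le\Lambda(a,u)+C\,\frac{h^2}\eps\,\big(\tv(a)+\tv(u)\big).
\]
\end{lemma}

\begin{proof}
The map $M_h$ preserves order and constants. Hence, for $c\in[0,K]$,
\[
|M_ha-c|\le M_h(a\vee c)-M_h(a\wedge c).
\]
Apply Lemma~\ref{lem:cons} to $a\vee c$ and $a\wedge c$, whose discrete gradients are bounded by $|\nabla_na|$. Then choose $c=u(y)$ and integrate in $y$. Since $\int\theta_y(x)\,dy\le C/\eps$, we get
\[
\Lambda(M_ha,u)\le\Lambda(a,u)+h\iint m\cdot\nabla\omega_\eps(x-y)\,\Theta\big(a(x),u(y)\big)\,dx\,dy+C\,\frac{h^2}\eps\,\tv(a).
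\]
Next, use~\eqref{eq:kru} in the variable $y$, with $c=M_ha(x)$ and $\chi=\omega_\eps(x-\cdot)$, and integrate in $x$:
\[
\Lambda(M_ha,S_hu)\le\Lambda(M_ha,u)-\int_0^h\!\!\iint m\cdot\nabla\omega_\eps(x-y)\,\Theta\big(M_ha(x),S_su(y)\big)\,dx\,dy\,ds .
\]
Add the two inequalities. As $\Theta$ is Lipschitz and $\|\nabla\omega_\eps\|_1\le C/\eps$, the two flux terms add up to at most
\[
C\,\frac h\eps\Big(\|M_ha-a\|_1+\sup_{s\le h}\|S_su-u\|_1\Big).
\]
By~\eqref{eq:tv2} and Theorem~\ref{thm:kru}, this is at most $C\,h^2\eps^{-1}\big(\tv(a)+\tv(u)\big)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BGRS} C.~Bahadoran, H.~Guiol, K.~Ravishankar, and E.~Saada. Euler hydrodynamics of one-dimensional attractive particle systems. \emph{Ann. Probab.}, 34:1339--1369, 2006.
\bibitem{Coc} C.~Cocozza-Thivent. Processus des misanthropes. \emph{Z. Wahrsch. Verw. Gebiete}, 70:509--523, 1985.
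\bibitem{CMR} R.~M. Colombo, M.~Mercier, and M.~D. Rosini. Stability and total variation estimates on general scalar balance laws. \emph{Commun. Math. Sci.}, 7:37--65, 2009.
\bibitem{CM} M.~G. Crandall and A.~Majda. Monotone difference approximations for scalar conservation laws. \emph{Math. Comp.}, 34:1--21, 1980.
\bibitem{Daf} C.~M. Dafermos. \emph{Hyperbolic Conservation Laws in Continuum Physics}. Springer, fourth edition, 2016.
\bibitem{FT} J.~Fritz and B.~T\'oth. Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas. \emph{Comm. Math. Phys.}, 249:1--27, 2004.
\bibitem{GP} F.~Golse and B.~Perthame. Optimal regularizing effect for scalar conservation laws. \emph{Rev. Mat. Iberoam.}, 29:1477--1504, 2013.
\bibitem{GPV} M.~Z. Guo, G.~C. Papanicolaou, and S.~R.~S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.}, 118:31--59, 1988.
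\bibitem{JM} M.~Jara and O.~Menezes. Non-equilibrium fluctuations of interacting particle systems. Preprint, 2018.
\bibitem{Joh} K.~Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.}, 209:437--476, 2000.
\bibitem{KL} C.~Kipnis and C.~Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.
\bibitem{Kos} E.~Kosygina. The behavior of the specific entropy in the hydrodynamic scaling limit. \emph{Ann. Probab.}, 29:1086--1110, 2001.
\bibitem{Kru} S.~N. Kru\v zkov. First order quasilinear equations with several independent variables. \emph{Mat. Sb.}, 81(123):228--255, 1970.
\bibitem{Kuz} N.~N. Kuznetsov. Accuracy of some approximate methods for computing the weak solutions of a first-order quasi-linear equation. \emph{USSR Comput. Math. Math. Phys.}, 16:105--119, 1976.
\bibitem{Lan} C.~Landim. Conservation of local equilibrium for attractive particle systems on $\Z^d$. \emph{Ann. Probab.}, 21:1782--1808, 1993.
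\bibitem{Lig} T.~M. Liggett. Coupling the simple exclusion process. \emph{Ann. Probab.}, 4:339--356, 1976.
\bibitem{MMM} D.~Marahrens, A.~Menegaki, and C.~Mouhot. A consistency-stability approach to scaling limits of zero-range processes. Preprint, 2024.
\bibitem{Mar} K.~Marton. A simple proof of the blowing-up lemma. \emph{IEEE Trans. Inform. Theory}, 32:445--446, 1986.
\bibitem{Rez} F.~Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\Z^d$. \emph{Comm. Math. Phys.}, 140:417--448, 1991.
\bibitem{Sep} T.~Sepp\"al\"ainen. Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process. \emph{Ann. Probab.}, 27:361--415, 1999.
\bibitem{Tar} L.~Tartar. Compensated compactness and applications to partial differential equations. In \emph{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium, Vol.~IV}, pages 136--212. Pitman, 1979.
\bibitem{Yau} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.}, 22:63--80, 1991.
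\end{thebibliography}

\end{document}
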